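\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}

\title{Quantum noise and the energy-capacity inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We give a short proof of Polterovich's noise-localization
uncertainty relation. The phase space is coupled to a system of pointers,
and the energy-capacity inequality is applied to one subset of the enlarged
space. Neither quasi-states nor colorings of covers are needed, and the
constant depends only on the multiplicity of the cover. An example shows
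that this dependence cannot be removed in dimensions six and higher.
\end{abstract}

\section{Introduction}

Polterovich \cite{P} discovered that locating a quantum system within a
small region of phase space produces noise, at least in inverse proportion
to the size of the region. His proof rests on function theory on symplectic
manifolds. The purpose of this note is to derive the result from two
explicit Hamiltonian motions and the energy-capacity inequality.

\subsection{Registration and its noise}

Let $(M,\omega)$ be a closed connected symplectic manifold,
$\cU=\{U_1,\dots,U_L\}$ an open cover, and $f=(f_1,\dots,f_L)$ a smooth
partition of unity subordinated to $\cU$. For $\alpha\in\R^L$ write
$\alpha\cdot f=\sum\alpha_if_i$. Functions carry the uniform norm and
operators the operator norm.

When $[\omega]/2\pi$ is integral, fix a Berezin-Toeplitz quantization
\cite{BMS}. This is a sequence of positive unital linear maps $T_m$ from
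$C^\infty(M)$ to the Hermitian operators on finite-dimensional Hilbert
spaces, with $\hbar=1/m$. The only other property we use is the
correspondence principle, in the form
\begin{equation}\label{eq-corr}
\lim_{m\to\infty} m\,\|[T_m(g),T_m(h)]\|=\|\{g,h\}\|\;.
\end{equation}
Registration of the system in one of the sets $U_i$ is described by the
positive operator valued measure (POVM) $A^{(m)}=\{T_m(f_i)\}$.

A POVM $A=\{A_1,\dots,A_L\}$ is a {\it smearing} of a POVM $B$ if
$A_i=\int\gamma_i\,dB$ for some measurable partition of unity $\gamma$ on
the value space of $B$. Put $B(u)=\int u\,dB$ and
$\Delta_B(u)=B(u^2)-B(u)^2$. The {\it inherent noise} of $A$ is
$$\cN_{in}(A)=\inf_{B,\gamma}\;\max_{\alpha\in[-1,1]^L}
\|\Delta_B(\alpha\cdot\gamma)\|\;,$$
where $(B,\gamma)$ runs over all presentations of $A$ as a smearing.

\subsection{The uncertainty relation}

The {\it displacement energy} $E(Z)$ of a subset $Z$ of a symplectic
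manifold is the infimum of $\int_0^1(\max F_t-\min F_t)\,dt$ over compactly
supported Hamiltonians whose time one map takes $Z$ off its closure. A cover
has {\it multiplicity} $\le k$ if no point lies in more than $k$ of its
sets.

\begin{thm}\label{thm-noise}
Let $\cU$ have multiplicity $\le k$, and let $E(U_i)\le\cA$ for all $i$.
Then for all sufficiently large $m$
$$\cN_{in}(A^{(m)})\cdot\cA\;\ge\;\frac{\hbar}{11k^3}\;.$$
\end{thm}

Theorem 1.1 of \cite{P} asserts that
$\cN_{in}(A^{(m)})\cdot\cA\ge C(d,p)\hbar$ for {\it $(d,p)$-regular} covers.
In such a cover each $\overline U_i$ meets at most $d$ other closures, and
$U_i$ is displaced with energy $\le\cA$ by a Hamiltonian supported in its
$p$ times iterated star. The multiplicity is then at most $d+1$, so we
recover that theorem with $C=1/(11(d+1)^3)$. The condition on the supports
is not needed.

As in \cite{P}, the quantum statement follows from a classical one. Put
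$$\nu(f)=\max_{\alpha,\beta\in[-1,1]^L}\|\{\alpha\cdot f,\beta\cdot f\}\|\;.$$
Its infimum over $f$ is the Poisson bracket invariant $pb(\cU)$.

\begin{thm}\label{thm-pb}
Let $\cU$ be a cover of multiplicity $\le k$ of any closed symplectic
manifold, with $E(U_i)\le\cA$ for all $i$. Then
$$pb(\cU)\cdot\cA\;\ge\;\frac{\pi}{16k^3}\;.$$
\end{thm}

Since one may take $k=L$, this contains \cite[Theorem 4.8(i)]{P}.
Remark \ref{rem-constant} improves the right hand side to $1/(4k^2)$.

Here is the idea. Attach $L$ pointers to the system, and let the $i$-th one
measure $f_i$. If $\nu(f)$ is small, the measurements hardly disturb one
another, so the readings are reliable for a large ball $D$ of initial pointer
states. A reliable reading tells us which $U_i$ to displace, and this lets us
displace all of $M\times D$ with energy about $2k\cA$. The energy-capacity
inequality then says that $D$ cannot be large.

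\medskip
\noindent{\sc Comparison with earlier work:}
The proof in \cite{P} develops the method of Entov, Polterovich and Zapolsky
\cite{EPZ}; see also \cite{PR}. It merges the sets of the cover by coloring
a power of the intersection graph, and homogenizes a spectral invariant into
a partial quasi-state. It then proves a quasi-morphism estimate, deduces a
Poisson bracket inequality, and iterates that inequality over the colors.
Later papers \cite{Se,GT,Ta,BT} remove the parameter $p$, under assumptions
on the manifold or on the sets, through a finer Floer-theoretic study of
disjointly supported Hamiltonians. Quasi-states and colorings also underlie
the recent work \cite{D}. On surfaces there are elementary proofs, with a
constant independent of the cover \cite{BLT,Pa}. The present argument
compares with these as follows.
\begin{itemize}
\item All the steps of \cite{P} just listed are replaced by
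Propositions \ref{prop-measure} and \ref{prop-feedback}, which use only
Hamilton's equations.
\item The one hard input is the energy-capacity inequality for the product
of $M$ with a ball, a statement involving no covers or brackets. Usher's
proof of the general inequality \cite{U} does use Floer theory. For fine
covers the older inequality of Lalonde and McDuff \cite{LM} suffices, and
Floer homology disappears altogether (Remark \ref{rem-LM}).
\item The pointers are those of von Neumann's model of measurement
\cite{vN}, and the use of commutators with a displacing map goes back to
Eliashberg and Polterovich \cite{EP}. What appears to be new is their
combination. The passage from noise to brackets is that of \cite{P}.
\end{itemize}

\noindent{\sc Organization of the paper:}
Sections \ref{sec-quantum} and \ref{sec-pointers} contain the complete proofs
of Theorems \ref{thm-noise} and \ref{thm-pb}. The other two sections are
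complements. Section \ref{sec-Liouville} treats the variant for Liouville
domains given in \cite{P}, and Section \ref{sec-further} shows that the
constant in Theorem \ref{thm-pb} must depend on $k$.

\section{From noise to Poisson brackets}\label{sec-quantum}

\begin{prop}[\cite{P}]\label{prop-quantum}
$\liminf_{m\to\infty}m\cdot\cN_{in}(A^{(m)})\ge\nu(f)/2$.
\end{prop}

\begin{proof}
Let $B$ be a POVM and $w$ a bounded measurable complex function. The
Cauchy-Schwarz inequality gives
$|\langle B(w)\xi,\eta\rangle|^2\le\langle B(|w|^2)\xi,\xi\rangle\,|\eta|^2$,
that is, $B(w)^*B(w)\le B(|w|^2)$. For $w=u\pm iv$ with $u,v$ real this reads
$$\pm i\,[B(u),B(v)]\le\Delta_B(u)+\Delta_B(v)\;.$$
Let $(B,\gamma)$ present $A^{(m)}$ as a smearing, and take
$u=\alpha\cdot\gamma$, $v=\beta\cdot\gamma$ with $\alpha,\beta\in[-1,1]^L$.
Then $B(u)=T_m(\alpha\cdot f)$ and $B(v)=T_m(\beta\cdot f)$. Taking norms and
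the infimum over $(B,\gamma)$, we get
$$\|[T_m(\alpha\cdot f),T_m(\beta\cdot f)]\|\le2\,\cN_{in}(A^{(m)})\;.$$
Choose $\alpha,\beta$ realizing $\nu(f)$ and apply \eqref{eq-corr}.
\end{proof}

\section{Symplectic geometry of pointers}\label{sec-pointers}

\subsection{Preliminaries}

We work in $X=M\times\R^L\times\R^L$, with points $(z,x,y)$ and symplectic
form $\omega+\sum dx_i\wedge dy_i$. Think of $y_i$ as the position of the
$i$-th pointer and of $x_i$ as its momentum, so that
$\dot y_i=\partial H/\partial x_i$ and $\dot x_i=-\partial H/\partial y_i$.

If $G_t$ and $F_t$ generate flows $\phi_t$ and $\psi_t$, then $\phi_t\psi_t$
is generated by $G_t+F_t\circ\phi_t^{-1}$, and $\psi_t^{-1}$ by
$-F_t\circ\psi_t$. Hence, for any symplectomorphism $\theta$, the path
\begin{equation}\label{eq-comm}
\theta\psi_t^{-1}\theta^{-1}\psi_t\quad\text{is generated by}\quad
(F_t\circ\theta-F_t)\circ\psi_t\theta^{-1}\;.
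\end{equation}

\begin{thm}[Energy-capacity inequality \cite{U}]\label{thm-ec}
Let $V$ be an open subset of a closed symplectic manifold. Let $H\ge0$ be a
smooth function supported in $V$ which takes each of the values $0$ and
$\max H$ on a non-empty open set. If the flow of $H$ has no non-constant
closed orbits of period $\le1$, then $\max H\le E(V)$.
\end{thm}

A {\it ball of capacity $a$} is the image $D\subset\R^{2L}$ of
$\{w\in\R^{2L}:\pi|w|^2\le a\}$ under a symplectic embedding. For such a ball
\begin{equation}\label{eq-ec}
E(M\times D)\ge a\quad\text{in } X\;.
\end{equation}
Indeed, a compactly supported displacement takes place in the product of $M$
with a large torus. Apply Theorem \ref{thm-ec} there to $H=h(\pi|w|^2)$,
where $h$ is constant near $0$, vanishes near $a$, and satisfies
$-1<h'\le0$. The non-constant orbits have period $1/|h'|>1$, and $h(0)$ can
be arbitrarily close to $a$.

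\medskip
From now on $\cU$ is as in Theorem \ref{thm-pb}. Define the set of
{\it reliable readings}
$$\cR=\{(z,x,y)\in X\;:\;\max_i y_i>0,\ \text{ and }\ z\in U_i
\text{ whenever } y_i\ge0\}\;.$$

\subsection{Measurement}

Put $\delta=1/(4k)$ and take any $r>0$ with $r\,\nu(f)<2\delta$. The ellipsoid
$$D=\Big\{\sum_i \frac{x_i^2}{r^2}+\sum_i\frac{(y_i+2\delta)^2}{\delta^2}
\le1\Big\}$$
is a ball of capacity $\pi r\delta$, by an affine change of coordinates. On
$D$ we have $|x_i|\le r$ and $-3\delta\le y_i\le-\delta$. Let $\Phi:X\to X$ be
the time one map of the Hamiltonian $\sum x_if_i(z)$.

\begin{prop}\label{prop-measure}
$\Phi(M\times D)\subset\cR$.
\end{prop}

\begin{proof}
Along a trajectory $x$ is constant, $z(t)$ follows the Hamiltonian flow of
$x\cdot f$ on $M$, and $\dot y_i=f_i(z(t))$. Since all $|x_j|\le r$,
$$\Big|\frac{d}{dt}f_i(z(t))\Big|\le\|\{f_i,x\cdot f\}\|\le r\,\nu(f)
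<2\delta\;.$$
So the average of $f_i(z(t))$ over $[0,1]$ is within $\delta$ of its final
value:
\begin{equation}\label{eq-error}
|y_i(1)-y_i(0)-f_i(z(1))|<\delta\;.
\end{equation}
For a trajectory starting in $M\times D$ this gives
$$f_i(z(1))-1/k<y_i(1)<f_i(z(1))\;.$$
If $y_i(1)\ge0$, then $f_i(z(1))>0$, and so $z(1)\in U_i$. The numbers
$f_i(z(1))$ add up to $1$ and at most $k$ of them are non-zero. Thus one of
them is $\ge1/k$, and the corresponding $y_i(1)$ is positive.
\end{proof}

\subsection{Feedback}

\begin{prop}\label{prop-feedback}
Every compact set $Z\subset\cR$ satisfies $E(Z)\le2k\cA$.
\end{prop}

\begin{proof}
Fix $\cA'>\cA$. Choose Hamiltonians $F^i_t$ on $M$, with flows $\psi^i_t$,
such that $\psi^i_1$ displaces $U_i$. After a change of time we can assume
that $\max F^i_t-\min F^i_t\le\cA'$ for all $t$. Lift these flows to $X$,
leaving $x$ and $y$ fixed.

By compactness there are $R,\eta>0$ such that $\max_i|x_i|\le R$ and
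$\max_iy_i\ge\eta$ on $Z$. Take a smooth $g:\R\to\R$ with $g=0$ on
$(-\infty,0]$ and $g'>2R$ on $[\eta,\infty)$. The projection of
$Z\cap\{y_i\ge0\}$ to $M$ is a compact subset of $U_i$. Let
$\rho_i\in C^\infty(M)$ equal $1$ near it and be supported in $U_i$. Denote
by $\theta_i$ the time one map of $-g(y_i)\rho_i(z)$, and put
$$\kappa^i_t=\theta_i\,(\psi^i_t)^{-1}\theta_i^{-1}\psi^i_t\;,\qquad
\kappa_t=\kappa^1_t\cdots\kappa^L_t\;.$$
All these maps preserve $y$ and commute with translations in $x$. On
$\{y_i\le0\}$ the map $\theta_i$ is the identity, and hence so is
$\kappa^i_t$.

\medskip
\noindent{\sc Step 1: $\kappa_1$ displaces $Z$.}
Let $(z,x,y)\in Z$. We claim that $\kappa^i_1$ adds $g'(y_i)$ to $x_i$ and
changes nothing else. This is clear if $y_i\le0$. If $y_i>0$, then
$z\in U_i$, so $\psi^i_1(z)\notin U_i$ and $\theta_i^{-1}$ fixes
$(\psi^i_1(z),x,y)$. Therefore $\kappa^i_1(z,x,y)=\theta_i(z,x,y)$, and the
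claim holds because $\rho_i=1$ near $z$. Consequently $\kappa_1$ adds
$(g'(y_1),\dots,g'(y_L))$ to $x$. Some entry of this vector exceeds $2R$, so
the image lies outside $Z$.

\medskip
\noindent{\sc Step 2: the energy.}
By \eqref{eq-comm}, the Hamiltonian of $\kappa^i_t$ is at most $\cA'$ in
absolute value and vanishes on $\{y_i\le0\}$. Since $y$ is preserved, the
product $\kappa_t$ has a Hamiltonian $K_t$ with
$$|K_t(z,x,y)|\le\cA'\cdot\#\{i:y_i\ge0\}\;.$$
The subset of $X$ where $\#\{i:y_i\ge0\}\le k$ is open and invariant under
$\kappa_t$. It contains $Z$, because $\cU$ has multiplicity $\le k$. Multiply
$K_t$ by a cut off function which is compactly supported in this subset and
equals $1$ near $\bigcup_{t\in[0,1]}\kappa_t(Z)$. The new Hamiltonian still
displaces $Z$, and its values lie in $[-k\cA',k\cA']$. Let $\cA'\to\cA$.
\end{proof}

\subsection{Proof of the main theorems}

Displacement energy is invariant under symplectomorphisms. By \eqref{eq-ec}
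and the two propositions,
$$\pi r\delta\;\le\;E(M\times D)\;=\;E(\Phi(M\times D))\;\le\;2k\cA$$
whenever $r\,\nu(f)<2\delta$. Hence $\nu(f)>0$, and letting
$r\to2\delta/\nu(f)$ we get
$$\nu(f)\cdot\cA\ge\frac{\pi\delta^2}{k}=\frac{\pi}{16k^3}\;.$$
This proves Theorem \ref{thm-pb}. Theorem \ref{thm-noise} follows by
Proposition \ref{prop-quantum}, since $\pi/32>1/11$. \qed

\begin{rem}\label{rem-LM}
Lalonde and McDuff \cite{LM} deduced from the non-squeezing theorem that, in
any symplectic manifold, an embedded ball of capacity $a$ has displacement
energy $\ge a/2$. Let $w(M)$ be the Gromov width of $M$. Their inequality
gives $E(M\times D)\ge\frac12\min(w(M),\pi r\delta)$. If $4k\cA<w(M)$, it can
replace \eqref{eq-ec} above, and both theorems follow with half the constant.
\end{rem}

\begin{rem}\label{rem-constant}
A better shaped ball gives a better constant. The product of a cube and a
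simplex
$$P=\Big\{|x_i|<r\ \text{ and }\ y_i<-\delta\ \text{ for all } i,\quad
\sum_i(y_i+\delta)>-\tfrac12\Big\}$$
contains balls of every capacity less than $r$ \cite{Tr,Sk}. For a trajectory
starting in $M\times P$, inequality \eqref{eq-error} again gives
$y_i(1)<f_i(z(1))$. It also shows that the sum of $y_i(1)$ over the at most
$k$ indices with $f_i(z(1))>0$ exceeds $1-\frac12-2k\delta=0$. Thus
$\Phi(M\times P)\subset\cR$, so $r\le2k\cA$, and
$$pb(\cU)\cdot\cA\ge\frac1{4k^2}\;.$$
This is the constant obtained in \cite[Section 5]{P}, with the number of sets
replaced by the multiplicity.
\end{rem}

\section{Covers by Liouville domains}\label{sec-Liouville}

Part (ii) of \cite[Theorem 4.8]{P} is a variant for sets which need not be
displaceable. It plays no role in Theorem \ref{thm-noise}, but we include a
short proof for completeness. Here we do use spectral invariants, together
with the rescaling argument of \cite{P}. Quasi-states are again unnecessary.

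Let $W\subset M$ be the interior of a compact domain with smooth boundary and
simply connected components. Suppose that $\overline W$ carries a Liouville
vector field pointing outward along the boundary. For $s\in(0,1]$ let $R_s$
be its flow at time $\log s$, so that $R_s^*\omega=s\omega$. The {\it
portability number} is $\chi(W)=\lim_{s\to0}E(R_sW,W)/s$, where
$E(\,\cdot\,,W)\ge E(\,\cdot\,)$ is the energy of displacement inside $W$.

\begin{thm}
Let $\pi_2(M)=0$, and let $\cU$ consist of $L$ such domains with
$\chi(U_i)\le\cA$. Then $pb(\cU)\cdot\cA\ge1/(2L^2)$.
\end{thm}

\begin{proof}
The spectral invariant $c$ of the fundamental class has the following
properties \cite{Sz,U}:
\begin{itemize}
\item[(a)] $c(H)$ lies in the action spectrum of $H$, which is nowhere dense;
\item[(b)] $|c(H)-c(G)|\le\int_0^1\|H_t-G_t\|\,dt$;
\item[(c)] $c(H\#G)\le c(H)+c(G)$, where
$(H\#G)_t=H_t+G_t\circ(\phi^t_H)^{-1}$ and $\phi^t_H$ is the flow of $H$;
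\item[(d)] $c(H)\le E(V)$ if $H$ is supported in $V$.
\end{itemize}
Let $H$ be supported in $U_i$, and extend $H^s=sH\circ R_s^{-1}$ by zero.
Closed orbits in $U_i$ bound discs in $U_i$, so the spectrum of $H^s$ is $s$
times that of $H$. By (a) and (b), $c(H^s)/s$ does not depend on $s$. Then (d)
gives $c(H)\le E(R_sU_i)/s$ for all $s$, whence $c(H)\le\cA$.

Put $g_j=f_1+\dots+f_j$ and $g_0=0$, and let $\tau>0$. At time $t$ the
Hamiltonians $\tau g_j$ and $\tau g_{j-1}\#\tau f_j$ differ by at most
$t\tau^2\|\{f_j,g_{j-1}\}\|\le t\tau^2\nu(f)$. By (b) and (c),
$$c(\tau g_j)\le c(\tau g_{j-1})+\cA+\tau^2\nu(f)/2\;.$$
By (a), $c(\tau g_0)=0$ and $c(\tau g_L)=\tau$. Summing over $j$ gives
$\tau\le L\cA+L\tau^2\nu(f)/2$. Take $\tau=2L\cA$.
\end{proof}

\section{Does the multiplicity matter?}\label{sec-further}

Question 8.1 of \cite{P}, now called the Poisson bracket conjecture, asks
whether $pb(\cU)\cdot\max_iE(U_i)$ is bounded below by a positive constant
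depending only on $(M,\omega)$. This holds on surfaces \cite{BLT}. Formula
\eqref{eq-comm} shows that it fails from dimension six on. The example was
suggested by the work of Opshtein and Schlenk \cite{OS}, where the complement
of a product of two fine grids in $\R^4$ is shown to be symplectically
narrow.

\begin{prop}
Let $\dim M=2n\ge6$. There are finite open covers of $M$ for which $pb(\cU)$
stays bounded while $\max_iE(U_i)\to0$.
\end{prop}

\begin{proof}
After rescaling $\omega$, cover $M$ by finitely many cubes $Q=(-1,1)^{2n}$,
each lying in a Darboux chart $(-6,6)^{2n}$ with coordinates $z_j=(p_j,q_j)$.
Fix a subordinated partition of unity $\{\sigma_\lambda\}$. Let $0<\ell\le1$.
A {\it grid} is a translate of
$\Gamma_0=(\ell\mathbb{Z}\times\R)\cup(\R\times\ell\mathbb{Z})\subset\R^2$.

\medskip
\noindent{\sc Step 1:} Let $\Gamma,\Gamma'$ be grids, and let $V\subset Q$
have closure disjoint from $\Gamma\times\Gamma'\times\R^{2n-4}$. We claim
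that $E(V)\le4\ell^2$.

Choose smooth $u,u':\R^2\to[-1,1]$ which vanish near $\Gamma$ and $\Gamma'$
respectively and change sign under $q\mapsto q+\ell$. Take them equal to
$\pm1$ outside such thin neighborhoods of the grids that
$\max(|u(z_1)|,|u'(z_2)|)=1$ on $V$. On $\R^{2n}$, let $\theta$ be the time
one map of $G=2u(z_1)p_3$, and let $\psi_t$ be the flow of $F=\ell p_1$. Since
$G\circ\psi_1=-G$, the path \eqref{eq-comm} ends at $\theta^2$, which adds
$4u(z_1)$ to $q_3$. The path changes only $z_1$ and $q_3$. Its Hamiltonian is
at most $\ell^2$ in absolute value, because $\theta$ keeps $z_1$ in its cell
of the grid.

In the same way, $2u'(z_2)q_3$ and $\ell p_2$ give a path which changes only
$z_2$ and $p_3$, and finally subtracts $4u'(z_2)$ from $p_3$. The product of
the two paths takes $V$ off $\overline Q$ and never moves a coordinate by
more than $4$. Cutting off its Hamiltonian inside the chart proves the claim.

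\medskip
\noindent{\sc Step 2:} For a large integer $N$ put
$\Gamma_j=\Gamma_0+(j\ell/N,j\ell/N)$, $j=1,\dots,N$. Choose smooth
$v_j:\R^2\to[0,1]$ equal to $1$ near $\Gamma_j$, supported within distance
$\ell/(3N)$ of it, and with $|dv_j|=O(N/\ell)$. Each point lies in at most two
of the supports. So near each point at most four of the $N^2$ functions
$$h_{ij}=1-v_i(z_1)v_j(z_2)$$
differ from $1$. Their sum $S$ is at least $N^2-4$, and
$\sum|dh_{ij}|=O(N/\ell)$. Hence $\sum|d(h_{ij}/S)|=O(1/(N\ell))$, which is
at most $1$ for large $N$.

The functions $\sigma_\lambda h_{ij}/S$, each formed in the chart of
$\sigma_\lambda$, make up a partition of unity on $M$. The sum of the lengths
of their differentials is bounded independently of $\ell$, and therefore so
is $\nu$. Since $h_{ij}$ vanishes near
$\Gamma_i\times\Gamma_j\times\R^{2n-4}$, Step 1 shows that each support has a
neighborhood of displacement energy $\le4\ell^2$. Take these neighborhoods as
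the cover, and let $\ell\to0$.
\end{proof}

\begin{question}
Does the same happen in dimension four? In higher dimensions, what is the
optimal dependence on $k$ in Theorem \ref{thm-pb}?
\end{question}

\end{document}
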